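\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\G}{\mathbb{G}}
\newcommand{\Gh}{\widehat{\mathbb{G}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ten}{\otimes}
\newcommand{\oten}{\mathbin{\overline{\otimes}}}
\newcommand{\mten}{\otimes_{\min}}
\newcommand{\dm}{\diamond}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\Gop}{\widehat{\Gamma}^{\mathrm{op}}}
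\newcommand{\Li}{L^\infty}
\newcommand{\B}{\mathcal{B}}
\newcommand{\n}{\mathsf{N}}
\newcommand{\nphi}{\mathfrak{n}_{\varphi}}
\newcommand{\nphih}{\mathfrak{n}_{\widehat\varphi}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Fej\'er representations for locally compact quantum groups]{Fej\'er representations for locally compact quantum groups and two counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the approximation property (AP) of an arbitrary locally compact quantum group is equivalent to a Fej\'er representation in its von Neumann algebraic, or its $C^*$-algebraic, crossed products. This removes the discreteness hypothesis from a theorem of Crann, Kazemi and Neufang. We then disprove the natural strengthening of each implication. First, for $n\geq3$ and $0<q<1$ there is an element of $C(SU_q(n))$ whose Fourier series cannot be summed with scalar weights, so the AP does not imply the central AP. Second, there is a discrete quantum group $\G$ without the AP for which $\Li(\Gh)$ is injective. In particular, injectivity of $\Li(\Gh)$ does not imply amenability of a discrete quantum group $\G$.
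\end{abstract}

\maketitle

\section{Introduction}

The Fourier series of a continuous function on the circle may diverge, but Fej\'er \cite{Fe} showed that the function is always recovered once suitable weights are inserted:
\begin{equation}\label{e:classical}
f(t)=\lim_N\sum_{|k|<N}\Bigl(1-\frac{|k|}{N}\Bigr)\wh f(k)e^{ikt}
\end{equation}
uniformly in $t$. An element $T$ of a crossed product by a discrete group also has a Fourier series, $\sum_sE(T\lambda(s)^*)\lambda(s)$, where $E$ is the canonical conditional expectation. The existence of weights that sum it is governed by the approximation property (AP) of Haagerup and Kraus \cite{HK}. Crann and Neufang \cite{CN} proved, for all locally compact groups, that such Fej\'er representations characterize the AP.

Crann, Kazemi and Neufang \cite{CKN} obtained the corresponding theorem for a discrete quantum group $\G$. They showed that $\G$ has the AP exactly when there is a net of finitely supported functionals $\wh f_\iota\in L^1(\Gh)$ such that, in every crossed product by $\G$,
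\begin{equation}\label{e:CKN}
T=\lim_\iota\sum_{\beta\in\Irr(\Gh)}\sum_{i,j,k}\frac{d_\beta}{\lambda_i^\beta}\,\la\wh f_\iota,\wh u^\beta_{ji}\ra\,E\bigl(T(\wh u^\beta_{ki})^*\bigr)\,\wh u^\beta_{kj}.
\end{equation}
Here $d_\beta$ and $\lambda_i^\beta$ are the constants in the Peter--Weyl relations, on which the proof rests. They proposed co-amenable type I quantum groups as the next case to study. More recently, Crann, De Ro and Krajczok \cite{CDK} characterized the AP of any locally compact quantum group by the equality of Fubini and weak* crossed products, extending one of the applications in \cite{CKN}.

We prove the Fej\'er representation itself for every locally compact quantum group, with no co-amenability, type I or regularity assumption (Theorem \ref{t:fejer}). The AP is equivalent to the validity of
\[
T=\lim_\iota\lim_j\sum_kE(b_jTu_{\xi_\iota,e_k})\,u_{\eta_\iota,e_k}^*,
\]
where the $u_{\xi,\eta}$ are coefficients of the fundamental unitary, $(e_k)$ is an orthonormal basis of $L^2(\G)$, and $(b_j)$ is an approximate identity of $C_0(\Gh)$. The convergence is $\sigma$-strong* in von Neumann crossed products and in norm in reduced crossed products. For discrete $\G$ this gives back \eqref{e:CKN}.

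The weights in \eqref{e:CKN} are matrices, and they come from convolution operators. For discrete groups, and more generally for unimodular discrete quantum groups, both implications hold in a stronger form \cite{HK,KR,DKV}. The AP allows one to use \emph{scalar} weights, as in \eqref{e:classical}; this is the central AP. Conversely, the AP follows from a representation $T=\lim\sum_kE(Ta_k)a'_k$ by \emph{arbitrary} finite sums, for trivial actions only; this is the weak* operator approximation property of $\Li(\Gh)$. One would like to have both statements without unimodularity. We show that both are false.

For $n\geq3$ and $0<q<1$ we construct an element of $C(SU_q(n))$ that takes the value $1$ at the identity, although each of its Fourier components vanishes there (Theorem \ref{t:scalar}). So the dual of $SU_q(n)$, which is amenable, fails the central AP. Equivalently, $\Rep(SU_q(n))$ fails the AP for tensor categories \cite[\S8]{DKV}. Arano \cite{Ar} had found central property (T) in this family, whereas the dual of $SU_q(2)$ is centrally weakly amenable \cite{DFY}. Our result is an analogue of the theorem of Lafforgue and de la Salle for $SL_3$ \cite{LS}.

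Using it, we construct a discrete quantum group $\G$ without the AP such that $\Li(\Gh)$ is injective (Theorem \ref{t:counter}). For unimodular discrete quantum groups, injectivity of $\Li(\Gh)$ implies amenability by a theorem of Ruan \cite{Ru}. Whether unimodularity can be dropped is a well-known question (see \cite{SV,Br}), which to our knowledge had remained open. Our example answers it negatively.

Section 2 fixes notation and states the results we quote. Section 3 proves the Fej\'er representation, and Section 4 contains the counterexamples.

\section{Preliminaries}

Inner products are linear in the first variable. For a vector $\xi\in H$ we write $|\xi\ra:\CC\to H$ for the associated operator and $\la\xi|$ for its adjoint. Numerical subscripts indicate tensor legs.

\subsection{Locally compact quantum groups}
We follow \cite{KV1,KV2}. Let $\G=(\Li(\G),\Gamma,\varphi,\psi)$ be a locally compact quantum group. The left Haar weight $\varphi$ has GNS map $\Lambda:\nphi\to L^2(\G)$, modular conjugation $J$ and modular group $\sigma$. Hats denote the corresponding objects of $\Gh$. The left fundamental unitary $W\in\Li(\G)\oten\Li(\Gh)$ satisfies
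\begin{gather}
\Gamma(x)=W^*(1\ten x)W,\qquad \Gop(y)=W(y\ten1)W^*,\label{e:W1}\\
(\id\ten\rho)(W)\wh\Lambda(a)=\wh\Lambda\bigl((\id\ten\rho)\Gop(a)\bigr),\qquad a\in\nphih,\ \rho\in L^1(\Gh).\label{e:W2}
\end{gather}
Put $\lambda(\omega)=(\omega\ten\id)(W)$ and $\wh\lambda(\wh f)=(\id\ten\wh f)(W^*)$. Let $\mathcal I$ be the left ideal of all $\omega\in L^1(\G)$ for which $\Lambda(x)\mapsto\omega(x^*)$ is bounded, and define $\wh{\mathcal I}\subseteq L^1(\Gh)$ likewise. For $\omega\in\mathcal I$ and $\wh f\in\wh{\mathcal I}$ we have $\lambda(\omega)\in\nphih$, $\wh\lambda(\wh f)\in\nphi$, and
\begin{equation}\label{e:planch}
\omega(x^*)=\la\wh\Lambda(\lambda(\omega)),\Lambda(x)\ra,\qquad \wh f(y^*)=\la\Lambda(\wh\lambda(\wh f)),\wh\Lambda(y)\ra
\end{equation}
for $x\in\nphi$, $y\in\nphih$. There is a subspace $\wh{\mathcal I}_0\subseteq\wh{\mathcal I}$, dense in $L^1(\Gh)$, such that each $x\in\wh\lambda(\wh{\mathcal I}_0)$ is entire for $\sigma$, with $\sigma_z(x)\in\nphi$ for all $z\in\CC$ \cite[Lemma 2.1]{DKV}.

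Let $M_{cb}$ be the space of those $m\in\Li(\G)$ for which some normal completely bounded map $\Theta(m)$ on $\Li(\Gh)$ satisfies
\begin{equation}\label{e:mult}
(\id\ten\Theta(m))(W^*)=W^*(m\ten1),
\end{equation}
with the norm $\|\Theta(m)\|_{cb}$. The unitary antipodes identify it with the space of left multipliers used in \cite{DKV}. The map $\Theta(m)$ preserves $C_0(\Gh)$ and extends, with the same cb-norm, to a normal $\Li(\G)$-bimodule map on $\B(L^2(\G))$ \cite{JNR}. We regard $L^1(\Gh)$ as a subspace of $M_{cb}$ through $\wh\lambda$, so that $\Theta(\wh f)=(\wh f\ten\id)\Gop$. The closure $Q$ of $L^1(\G)$ in $M_{cb}^*$ is a predual of $M_{cb}$. By definition, $\G$ has the \emph{AP} if $1$ lies in the weak* closure of $L^1(\Gh)$.

\begin{thm}[{\cite[Proposition 3.9, Theorem 4.4]{DKV}, \cite[Proposition 1.7]{HK}}]\label{t:AP}\leavevmode
\begin{enumerate}
\item Every element of $Q$ has the form $m\mapsto\rho((\Theta(m)\ten\id)X)$, where $X\in C_0(\Gh)\mten\mathcal K(H)$ and $\rho$ is a normal functional on $\Li(\Gh)\oten\B(H)$.
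\item If $\G$ has the AP, there is a net $(\wh g_i)$ in $L^1(\Gh)$ such that $(\Theta(\wh g_i)\ten\id)X\to X$ weak* for every von Neumann algebra $\n$ and every $X\in\Li(\Gh)\oten\n$.
\end{enumerate}
\end{thm}

\subsection{Compact and discrete quantum groups}
We refer to \cite{NT,KlS}. A compact quantum group $\HH$ has a reduced $C^*$-algebra $C(\HH)$, a Hopf $*$-algebra $\Pol(\HH)$ with counit $\eps$, a Haar state $h$, and a category $\Rep(\HH)$ of finite-dimensional unitary representations $v\in\B(H_v)\ten\Pol(\HH)$. For $\mu\in\Irr(\HH)$, let $P_\mu$ be the Fourier projection of $\Li(\HH)$ onto the coefficients of $\mu$, and put $\eps_\mu=\eps\circ P_\mu$.

Linear maps are applied to matrices entrywise. If $Z$ and $Z'$ are rectangular matrices over algebras $A$ and $A'$, then $Z\dm Z'$ is the matrix over $A\ten A'$ with entries $\sum_kZ_{ik}\ten Z'_{kj}$. For example, $\Gamma(v)=v\dm v$.

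The discrete quantum group $\G=\wh\HH$ has the \emph{central AP} if $1$ is a weak* limit of multipliers $m$ for which $\Theta(m)$ is a finite linear combination of the $P_\mu$. A $C^*$-algebra $A$ has the \emph{OAP} if there are bounded finite rank maps $\Phi_i$ on $A$ with $\Phi_i\ten\id\to\id$ pointwise in norm on $A\mten\mathcal K(\ell^2)$. This property passes to completely bounded retracts.

\begin{thm}[{\cite{KR}, \cite[\S6 and \S8]{DKV}}]\label{t:known}
Let $\HH$ be a compact quantum group.
\begin{enumerate}
\item The central AP of $\wh\HH$ depends only on the $C^*$-tensor category $\Rep(\HH)$.
\item If $\HH$ is of Kac type, then the AP of $\wh\HH$, the central AP of $\wh\HH$ and the OAP of $C(\HH)$ are equivalent.
\end{enumerate}
\end{thm}

Fix $0<q<1$ and write $\K_n=SU_q(n)$. The algebra $\Pol(\K_n)$ is generated by the entries of a unitary matrix $u$, subject to $\det_q(u)=1$ and, for $i<k$ and $j<l$,
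\begin{equation}\label{e:rel}
\begin{gathered}
u_{pj}u_{pl}=qu_{pl}u_{pj},\qquad u_{ip}u_{kp}=qu_{kp}u_{ip},\qquad u_{il}u_{kj}=u_{kj}u_{il},\\
u_{ij}u_{kl}-u_{kl}u_{ij}=(q-q^{-1})u_{il}u_{kj}.
\end{gathered}
\end{equation}
Since $\K_n$ is co-amenable, $C(\K_n)$ is the enveloping $C^*$-algebra of $\Pol(\K_n)$, and $\eps$ is bounded.

Let $(\delta_k)_{k\geq0}$ be the basis of $\ell^2$, and put $\sa\delta_k=\sqrt{1-q^{2k}}\,\delta_{k-1}$ and $\sfc\delta_k=q^k\delta_k$. Then
\[
\sa\sfc=q\sfc\sa,\qquad \sa^*\sa=1-\sfc^2,\qquad \sa\sa^*=1-q^2\sfc^2.
\]
For $1\leq i<n$, the representation $\pi_i$ sends $u$ to the matrix with the block $\left(\begin{smallmatrix}\sa&-q\sfc\\ \sfc&\sa^*\end{smallmatrix}\right)$ in rows and columns $i,i+1$, and the identity elsewhere. Each $t$ in the diagonal torus $T_n\subseteq SU(n)$ gives a character with $\chi_t(u)=t$. Write $\pi*\pi'=(\pi\ten\pi')\Gamma$. For a word $\mathbf i=(i_1,\dots,i_p)$, let $\pi_{\mathbf i}=\pi_{i_1}*\dots*\pi_{i_p}$, acting on $H_{\mathbf i}=(\ell^2)^{\ten p}$. There are a continuous unitary representation $z_{\mathbf i}$ and an automorphism $\varsigma_{\mathbf i}$ of $T_n$ such that
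\begin{equation}\label{e:twist}
\chi_t*\pi_{\mathbf i}=\Ad z_{\mathbf i}(t)\circ(\pi_{\mathbf i}*\chi_{\varsigma_{\mathbf i}(t)}).
\end{equation}
For a single letter $i$, this is checked on generators, with $z_i(t)\delta_k=(t_{i+1}/t_i)^k\delta_k$ and with $\varsigma_i$ interchanging $t_i$ and $t_{i+1}$. The general case follows by induction.

The next result combines Soibelman's classification of representations \cite{So} with the Reshetikhin--Yakimov formula for the Haar state \cite{RY}; see \cite[\S3]{To} or \cite[\S4]{KS}.

\begin{thm}\label{t:soib}
Let $\mathbf i$ be a reduced word for the longest element of the symmetric group $S_n$. The map sending $x\in C(\K_n)$ to $t\mapsto(\pi_{\mathbf i}*\chi_t)(x)$ extends to an isomorphism $\Li(\K_n)\cong\Li(T_n;\B(H_{\mathbf i}))$.
\end{thm}

By \eqref{e:twist}, the same holds with $\chi_t$ inserted at any other position in the word.

\subsection{Actions and crossed products}
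An action of $\G$ on a von Neumann algebra $\n\subseteq\B(H)$ is a normal unital injective $*$-homomorphism $\alpha:\n\to\Li(\G)\oten\n$ with $(\Gamma\ten\id)\alpha=(\id\ten\alpha)\alpha$. We identify $y\in\Li(\Gh)$ with $y\ten1\in\B(L^2(\G)\ten H)$. The crossed product $\G\ltimes_\alpha\n$ is the von Neumann algebra generated by $\alpha(\n)$ and $\Li(\Gh)$.

An action on a non-degenerate $C^*$-algebra $A\subseteq\B(H)$ is a non-degenerate $*$-homomorphism $\alpha:A\to M(C_0(\G)\mten A)$ satisfying the same identity, such that the closed span of $(C_0(\G)\ten1)\alpha(A)$ is $C_0(\G)\mten A$. The closed span of $\alpha(A)C_0(\Gh)$ is a $C^*$-algebra, the reduced crossed product $\G\ltimes_{\alpha,r}A$.

In both settings the dual action is a restriction of the action $\wh\alpha(T)=\widetilde W_{12}^*T_{23}\widetilde W_{12}$ of $\Gh^{\mathrm{op}}$ on $\B(L^2(\G)\ten H)$, where $\widetilde W$ is the left fundamental unitary of $\Gh^{\mathrm{op}}$ \cite{Va}. It satisfies
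\[
\wh\alpha(x)=1\ten x\quad(x\in\Li(\G)\oten\B(H)),\qquad\wh\alpha(y)=\Gop(y)\ten1\quad(y\in\Li(\Gh)).
\]
We write $E=(\wh\varphi\ten\id)\wh\alpha$ for the associated operator-valued weight, and put
\[
T\cdot\wh f=(\wh f\ten\id)\wh\alpha(T)=(\Theta(\wh f)\ten\id)(T),\qquad\wh f\in L^1(\Gh).
\]
Equation \eqref{e:W2} says that $(\wh\Lambda\ten\id)\Gop(a)=W|\wh\Lambda(a)\ra_1$. Hence, for $a,b\in\nphih$ and any $T$, the operator $b^*Ta$ lies in the domain of $E$, and
\begin{equation}\label{e:E}
E(b^*Ta)=R_b(T)|\wh\Lambda(a)\ra_1,\qquad\text{where }R_b(T)=\la\wh\Lambda(b)|_1W_{12}^*\,\wh\alpha(T)\,W_{12}.
\end{equation}

\section{Fej\'er representations}

In this section $\G$ is any locally compact quantum group. Fix an orthonormal basis $(e_k)$ of $L^2(\G)$. Fix also an approximate identity $(b_j)$ of $C_0(\Gh)$ consisting of positive contractions in the dense left ideal $C_0(\Gh)\cap\nphih$. In place of coefficients of irreducible representations we use
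\[
u_{\xi,\eta}=\la\xi|_1W|\eta\ra_1\in C_0(\Gh),\qquad\xi,\eta\in L^2(\G).
\]
Suppose that $\xi=J\Lambda(c)$ with $c\in\nphi$. For $x\in\nphi$ we have $x\xi=JcJ\Lambda(x)$, so $\la x^*\eta,\xi\ra=\la Jc^*J\eta,\Lambda(x)\ra$. By \eqref{e:planch},
\begin{equation}\label{e:coef}
u_{\xi,\eta}\in\nphih\quad\text{and}\quad\wh\Lambda(u_{\xi,\eta})=Jc^*J\eta\qquad\text{for all }\eta\in L^2(\G).
\end{equation}

\begin{defn}
A \emph{Fej\'er pair} is a pair $(\xi,\eta)\in J\Lambda(\nphi)\times L^2(\G)$ for which there is $\wh f\in L^1(\Gh)$ with $\wh f(y^*)=\wh\varphi(y^*u_{\xi,\eta})$ for all $y\in\nphih$. This functional $\wh f$ is unique, and we call it the \emph{kernel} of the pair.
\end{defn}

\begin{lem}\label{l:dense}
The kernels of Fej\'er pairs form a dense linear subspace of $L^1(\Gh)$.
\end{lem}

\begin{proof}
By \eqref{e:planch} and \eqref{e:coef}, the kernels are the $\wh f\in\wh{\mathcal I}$ for which $\Lambda(\wh\lambda(\wh f))$ belongs to
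\[
\mathcal D=\{Jc^*J\eta:c\in\nphi,\ \eta\in L^2(\G)\}.
\]
Given $c_1,c_2\in\nphi$, put $c=(c_1^*c_1+c_2^*c_2)^{1/2}\in\nphi$ and write $c_i=v_ic$ with $v_i\in\Li(\G)$. Then $\sum_iJc_i^*J\eta_i=JcJ\sum_iJv_i^*J\eta_i$. So $\mathcal D$ is a linear subspace, and hence so is the set of kernels.

Let $\wh g_1,\wh g_2\in\wh{\mathcal I}_0$ and $x_i=\wh\lambda(\wh g_i)$. Then $\Lambda(x_1x_2)=J\sigma_{i/2}(x_2)^*J\Lambda(x_1)\in\mathcal D$, so $\wh g_1\star\wh g_2$ is a kernel. These products span a dense subspace because $\wh\Gamma$ is injective.
\end{proof}

The next lemma takes the place of the Peter--Weyl computation in \cite{CKN}.

\begin{lem}\label{l:sum}
Let $(\xi,\eta)$ be a Fej\'er pair with kernel $\wh f$, let $b\in\nphih$, and let $T\in\B(L^2(\G)\ten H)$. Then
\begin{equation}\label{e:sum}
\sum_kE(b^*Tu_{\xi,e_k})\,u_{\eta,e_k}^*=(b^*T)\cdot\wh f,
\end{equation}
where the finite partial sums converge $\sigma$-strongly*. If $T\in\G\ltimes_{\alpha,r}A$, then the coefficients $E(b^*Tu_{\xi,e_k})$ lie in $\alpha(A)$ and the convergence is in norm.
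\end{lem}

\begin{proof}
Write $\xi=J\Lambda(c)$ and $a=u_{\xi,\eta}$. For a finite set $\mathcal F$ of indices, let $p_{\mathcal F}$ be the projection onto the span of $\{e_k:k\in\mathcal F\}$. Since $u_{\eta,e_k}^*=\la e_k|_1W^*|\eta\ra_1$, equations \eqref{e:E} and \eqref{e:coef} give
\begin{equation}\label{e:partial}
\sum_{k\in\mathcal F}E(b^*Tu_{\xi,e_k})u_{\eta,e_k}^*=R_b(T)\,(Jc^*Jp_{\mathcal F})_1\,W_{12}^*|\eta\ra_1.
\end{equation}
This converges $\sigma$-strongly* as $p_{\mathcal F}\uparrow1$. As $Jc^*J\in\Li(\G)'$, the operator $(Jc^*J)_1$ commutes with $W_{12}$, and the limit is
\[
\la\wh\Lambda(b)|_1W_{12}^*\,\wh\alpha(T)\,|\wh\Lambda(a)\ra_1.
\]
Thus \eqref{e:sum} will follow once we show that
\[
\la\wh\Lambda(b)|_1W_{12}^*Z|\wh\Lambda(a)\ra_1=(\wh f\ten\id)\bigl(\Gop(b^*)_{12}Z\bigr)
\]
for all $Z\in\Li(\Gh)\oten\B(L^2(\G)\ten H)$. Both sides are normal right $\B(L^2(\G)\ten H)$-module maps of $Z$, so we may take $Z=z\ten1$. Apply a normal state $\rho$ of $\Li(\Gh)$ and put $y=(\id\ten\rho)\Gop(b)$. The right side becomes $\wh f(y^*z)$. By \eqref{e:W2}, the left side becomes
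\[
\la z\wh\Lambda(a),\wh\Lambda(y)\ra=\wh\varphi((z^*y)^*a)=\wh f(y^*z).
\]

For the last assertion, first let $T=\alpha(x)y$ with $x\in A$ and $y\in C_0(\Gh)$. By \eqref{e:W1},
\[
R_b(T)=\la\wh\Lambda(b)|_1\,(\id\ten\alpha)\alpha(x)\,y_1.
\]
We have $L^2(\G)=C_0(\G)L^2(\G)$ and $(C_0(\G)\ten1)\alpha(x)\subseteq C_0(\G)\mten A$. So $R_b(T)$ lies in the norm closed span of the operators $\la\zeta|\ten\alpha(x')$ with $\zeta\in L^2(\G)$ and $x'\in A$. By continuity, this holds for all $T\in\G\ltimes_{\alpha,r}A$. Now \eqref{e:E} shows that the coefficients lie in $\alpha(A)$. Since each $\la\zeta|Jc^*Jp_{\mathcal F}$ converges in norm, so does \eqref{e:partial}.
\end{proof}

For reduced crossed products we need one more lemma, whose discrete case is proved in \cite[\S3]{CKN}.

\begin{lem}\label{l:Q}
For $T\in\G\ltimes_{\alpha,r}A$ and $\phi\in(\G\ltimes_{\alpha,r}A)^*$, the functional $\omega_{T,\phi}(m)=\phi((\Theta(m)\ten\id)T)$ on $M_{cb}$ belongs to $Q$.
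\end{lem}

\begin{proof}
The bimodule property gives $(\Theta(m)\ten\id)(\alpha(x)y)=\alpha(x)\Theta(m)(y)$ for $x\in A$ and $y\in C_0(\Gh)$. So $\omega_{T,\phi}$ is well defined, with norm at most $\|T\|\|\phi\|$. We may therefore assume that $T=\alpha(x)(\omega\ten\id)(W^*)$ with $\omega\in L^1(\G)$. Define $z\in\Li(\G)$ by
\[
\omega'(z)=\phi\bigl(\alpha(x)(\omega'\ten\id)(W^*)\bigr),\qquad\omega'\in L^1(\G).
\]
Then \eqref{e:mult} gives $\omega_{T,\phi}(m)=\omega(zm)$, so $\omega_{T,\phi}\in L^1(\G)\subseteq Q$.
\end{proof}

\begin{thm}\label{t:fejer}
For a locally compact quantum group $\G$, the following are equivalent.
\begin{enumerate}
\item $\G$ has the AP.
\item There is a net $(\xi_\iota,\eta_\iota)$ of Fej\'er pairs such that
\begin{equation}\label{e:fejer}
T=\lim_\iota\lim_j\sum_kE(b_jTu_{\xi_\iota,e_k})\,u_{\eta_\iota,e_k}^*
\end{equation}
in the weak* topology, for every action $\alpha$ on a von Neumann algebra $\n$ and every $T\in\G\ltimes_\alpha\n$.
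\item There is a net of Fej\'er pairs such that \eqref{e:fejer} holds in norm, for every action $\alpha$ on a $C^*$-algebra $A$ and every $T\in\G\ltimes_{\alpha,r}A$.
\end{enumerate}
In that case one net can be chosen for both \textup{(2)} and \textup{(3)}, with $\sigma$-strong* convergence in \textup{(2)}.
\end{thm}

\begin{proof}
Let $(\xi,\eta)$ be a Fej\'er pair with kernel $\wh f$. The map $T\mapsto T\cdot\wh f$ is a linear combination of normal completely positive maps, so it is $\sigma$-strong* continuous. Also $b_jT\to T$ $\sigma$-strongly*, and in norm if $T$ lies in a reduced crossed product. By Lemma \ref{l:sum}, in the respective topologies,
\begin{equation}\label{e:inner}
\lim_j\sum_kE(b_jTu_{\xi,e_k})u_{\eta,e_k}^*=T\cdot\wh f.
\end{equation}

Assume (2) or (3), and let $\wh f_\iota$ be the kernels of the pairs. Using the trivial action on $\B(H)$ or $\mathcal K(H)$, we get $(\Theta(\wh f_\iota)\ten\id)X\to X$ weak* for all $X\in C_0(\Gh)\mten\mathcal K(H)$. Theorem \ref{t:AP}(1) gives the AP.

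Conversely, assume the AP and take $(\wh g_i)$ as in Theorem \ref{t:AP}(2). For $T\in\G\ltimes_\alpha\n$,
\[
\wh\alpha(T\cdot\wh g_i)=(\Theta(\wh g_i)\ten\id)\wh\alpha(T)\longrightarrow\wh\alpha(T)
\]
weak*. As $\wh\alpha$ is a weak* homeomorphism onto its range, $T\cdot\wh g_i\to T$ weak*. Moreover $\wh g_i\to1$ weak* in $M_{cb}$ by Theorem \ref{t:AP}(1). So Lemma \ref{l:Q} gives $T\cdot\wh g_i\to T$ weakly for $T\in\G\ltimes_{\alpha,r}A$.

We finish by convexity. Let $\mathcal P$ be the set of functions on $L^1(\Gh)$ of the form $p(\wh f)=\nu(T\cdot\wh f-T)$, where either $T$ lies in a von Neumann crossed product and $\nu$ is a $\sigma$-strong* continuous seminorm, or $T$ lies in a reduced crossed product and $\nu$ is the norm. Let $p_1,\dots,p_l\in\mathcal P$ come from $T_1,\dots,T_l$. In the product of the corresponding locally convex spaces, $(T_1,\dots,T_l)$ lies in the weak closure of the linear subspace
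\[
\{(T_1\cdot\wh f,\dots,T_l\cdot\wh f):\wh f\in L^1(\Gh)\},
\]
and hence in its closure. Each $p_i$ is norm continuous. So by Lemma \ref{l:dense}, for each $\delta>0$ there is a kernel $\wh f$ with $p_i(\wh f)<\delta$ for all $i$. Indexing these kernels by the finite subsets of $\mathcal P$ and by $\delta$, we obtain a net along which every $p\in\mathcal P$ tends to $0$. By \eqref{e:inner}, the corresponding Fej\'er pairs have all the required properties.
\end{proof}

\begin{remark}\label{r:discrete}
The proof allows the kernels to be chosen from any set of kernels that is dense in $L^1(\Gh)$. If $\G$ is discrete, take $b_j=1$ and the functionals $\wh f=\wh\varphi(\,\cdot\,a)$ with $a\in\Pol(\Gh)$. Such an $\wh f$ is the kernel of $(J\Lambda(p),\wh\Lambda(a))$ for a large enough finite rank central projection $p\in\ell^\infty(\G)$. If the basis $(e_k)$ is adapted to the blocks of $\ell^\infty(\G)$, the sum \eqref{e:sum} is finite. It equals $T\cdot\wh f$, as does the sum in \eqref{e:CKN}, so we recover both Fej\'er theorems of \cite{CKN}. In particular, the trivial action on $\mathcal K(\ell^2)$ gives the known fact that $C(\Gh)$ has the OAP when $\G$ is discrete with the AP.
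\end{remark}

\section{Counterexamples}

For $2\leq m\leq n$, let $r:C(\K_n)\to C(\K_m)$ be the restriction map $u\mapsto u\oplus1_{n-m}$. The two-sided translation action of $\K_m$ on $\K_n$ is
\[
\beta=(r\ten\id\ten r)\Gamma^{(2)},\qquad\text{where }\Gamma^{(2)}=(\Gamma\ten\id)\Gamma.
\]

\subsection{Scalar summation on $SU_q(n)$}
We label the irreducible representations of $\K_3$ by their highest weights $[a,b]$, where $a,b\geq0$. The partition $(\mu_1,\mu_2,\mu_3)$ corresponds to $[\mu_1-\mu_2,\mu_2-\mu_3]$, and the conjugate of $[a,b]$ is $[b,a]$. As in \cite{LS}, we move to infinity in the Weyl chamber along a zigzag path whose steps have summable cost. The steps are provided by the following lemma. Put
\[
\vartheta=\bigl(1-(1-q^2)(1-q^4)\bigr)^{1/2}<1.
\]

\begin{lem}\label{l:step}
For all $k,l\geq0$ there is $z_{k,l}\in\Pol(\K_3)$ such that
\[
\|z_{k,l}\|\leq\frac{q\,\vartheta^k}{1-q^2}\qquad\text{and}\qquad\eps_\mu(z_{k,l})=\delta_{\mu,[l+2,k]}-\delta_{\mu,[l,k+1]}\quad\text{for all }\mu.
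\]
\end{lem}

\begin{proof}
The quantum minor $D=u_{11}u_{33}-qu_{13}u_{31}$ commutes with $u_{11}$, and it equals $u_{22}^*$ by the cofactor formula. We will normalize
\[
z=u_{13}u_{31}u_{11}^lD^k=u_{13}u_{31}(u_{22}^*)^ku_{11}^l.
\]

We first estimate its norm. Let $\pi=\pi_1*\pi_2*\pi_1$. Each $(\pi*\chi_t)(z)$ is a unimodular multiple of $\pi(z)$, so $\|z\|=\|\pi(z)\|$ by Theorem \ref{t:soib}. From the definitions,
\[
\pi(u_{13}u_{31})=q^2\,\sfc\ten\sfc^2\ten\sfc,\qquad\pi(u_{22})=\sa^*\ten\sa\ten\sa^*-q\,\sfc\ten1\ten\sfc.
\]
Let $g=1\ten\sfc^2\ten1$. Since $\sa\sfc^2=q^2\sfc^2\sa$, we have $\pi(u_{22})g=gZ$, where
\[
Z=\begin{pmatrix}\sa^*\ten\sa\ten1&\ \sfc\ten1\ten1\end{pmatrix}\begin{pmatrix}1\ten1\ten q^2\sa^*\\-1\ten1\ten q\sfc\end{pmatrix}.
\]
The row is a contraction, because $\sa^*\sa\ten\sa\sa^*+\sfc^2\ten1\leq1$. The column has norm at most $\vartheta$, because
\[
q^4\sa\sa^*+q^2\sfc^2=q^4+(q^2-q^6)\sfc^2\leq\vartheta^2.
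\]
Therefore $\|z\|\leq q^2\|g\,\pi(u_{22}^*)^k\|=q^2\|gZ^k\|\leq q^2\vartheta^k$.

Next we compute $\eps_\mu(z)$. Let $e_1,e_2,e_3$ now denote the basis of $\CC^3$, and let $V$ be the span of $e_1$ and $e_3$. Put $N=2k+l+2$ and $\zeta=(1+q^2)^{-1/2}(e_1\ten e_3-qe_3\ten e_1)$. By \eqref{e:rel}, $D=\la\zeta|u^{\ten2}|\zeta\ra$. So
\[
z=\la\xi\ten\zeta^{\ten k}|\,u^{\ten N}\,|\eta\ten\zeta^{\ten k}\ra,\qquad\xi=e_1\ten e_3\ten e_1^{\ten l},\quad\eta=e_3\ten e_1\ten e_1^{\ten l}.
\]
Thus $\eps_\mu(z)=\la p_\mu(\eta\ten\zeta^{\ten k}),\xi\ten\zeta^{\ten k}\ra$, where $p_\mu$ is the isotypic projection of $u^{\ten N}$ for $\mu$.

By quantum Schur--Weyl duality \cite{Ji}, the $\mu$ that occur correspond to the partitions of $N$ with at most three parts, and $p_\mu$ is the image of the associated central idempotent of the Hecke algebra. The action of the $R$-matrix on $e_i\ten e_j$ depends only on the relative order of $i$ and $j$. Hence the Hecke algebra preserves $V^{\ten N}$ and acts there as it does for $SU_q(2)$. So $p_\mu$ vanishes on $V^{\ten N}$ if $\mu_3>0$, and otherwise restricts to the $SU_q(2)$-isotypic projection of highest weight $\mu_1-\mu_2$.

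The unit vector $\zeta$ is $SU_q(2)$-invariant, so the factor $\zeta^{\ten k}$ can be dropped. The vectors $\xi,\eta\in V^{\ten(l+2)}$ have weight $l$, so only the highest weights $l+2$ and $l$ contribute. They correspond to $\mu=[l+2,k]$ and $\mu=[l,k+1]$. The two contributions are opposite, since $\xi\perp\eta$. The component of highest weight $l+2$ consists of the vectors orthogonal to $\zeta$ in every two adjacent legs. Its subspace of weight $l$ is therefore spanned by
\[
\sum_{p=0}^{l+1}q^p\,e_1^{\ten p}\ten e_3\ten e_1^{\ten(l+1-p)}.
\]
It follows that $\eps_{[l+2,k]}(z)=\kappa$, where $\kappa=q/\sum_{p=0}^{l+1}q^{2p}\geq q(1-q^2)$. Take $z_{k,l}=z/\kappa$.
\end{proof}

The next lemma lets us pass to larger $n$. It will be used again in Section \ref{s:inj}.

\begin{lem}\label{l:lift}
For $2\leq m\leq n$ there is a completely bounded map $s:C(\K_m)\to C(\K_n)$ with $rs=\id$ and $\beta s=(\id\ten s\ten\id)\Gamma^{(2)}$.
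\end{lem}

\begin{proof}
By composing such maps, we may assume that $m=n-1$. Let $I$ be the ideal of $\Pol(\K_n)$ generated by the $u_{in}$ and $u_{ni}$ with $i<n$. It is the kernel of the quotient map $r_0:u\mapsto u\oplus\det_q^{-1}$ onto $\Pol(U_q(m))$. Passing to enveloping $C^*$-algebras gives $C(\K_n)/\overline I=C(U_q(m))$. Put $d=u_{nn}$, and note that $r_0(d)$ is a central unitary.

We claim that $\|yd^k\|=O(q^k)$ for each $y\in I$. The $y\in\Pol(\K_n)$ with this property form a left ideal. For $i,j<n$, the relations \eqref{e:rel} give
\begin{gather*}
u_{in}d^k=q^kd^ku_{in},\qquad u_{nj}d^k=q^kd^ku_{nj},\\
u_{ij}d^k=d^ku_{ij}+(q-q^{-1})\frac{1-q^{2k}}{1-q^2}\,d^{k-1}u_{in}u_{nj}.
\end{gather*}
So this left ideal contains the generators of $I$ and is stable under right multiplication by all entries of $u$. This proves the claim.

Consider the completely positive contractions $\Phi_k(x)=(d^*)^kxd^k$. For $x\in\Pol(\K_n)$ we have $d^*xd-x\in I$, so
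\[
\|\Phi_{k+1}(x)-\Phi_k(x)\|=\|\Phi_k(d^*xd-x)\|=O(q^k).
\]
Hence $(\Phi_k)$ converges pointwise in norm on $C(\K_n)$. The limit $\Phi$ vanishes on $\overline I$ and satisfies $r_0\Phi=r_0$. It therefore induces a completely positive section $s_0:C(U_q(m))\to C(\K_n)$ of $r_0$. Since $\beta(d)=1\ten d\ten1$, this section is equivariant for two-sided translation by $\K_m$.

Finally, $u_{ij}\mapsto u_{ij}\ten z$ defines a Haar state preserving embedding of $C(U_q(m))$ in $C(\K_m)\mten C(\mathbb T)$. It sends $\det_q$ to $1\ten z^m$, and restriction to $\K_m$ becomes evaluation at $z=1$. The degree in the $u_{ij}$ gives a $\mathbb Z/m$-grading $x=\sum_{p=0}^{m-1}x_p$ of $C(\K_m)$. The map $s_1(x)=\sum_{p=0}^{m-1}x_p\ten z^p$ is then a completely bounded equivariant section $C(\K_m)\to C(U_q(m))$. Take $s=s_0s_1$.
\end{proof}

\begin{thm}\label{t:scalar}
Let $0<q<1$ and $n\geq3$. There is $x\in C(SU_q(n))$ such that
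\[
\eps(x)=1\qquad\text{and}\qquad\eps(P_\mu x)=0\quad\text{for all }\mu\in\Irr(SU_q(n)).
\]
Consequently $\|x-\sum_\mu c_\mu P_\mu x\|\geq1$ for every finitely supported family of scalars $(c_\mu)$, and the dual of $SU_q(n)$ has the AP but not the central AP.
\end{thm}

\begin{proof}
First let $n=3$. For $j\geq1$ put $y_j=z_{j-1,j}+z_{j+1,j-1}^*$. Since $\eps_\mu(y^*)=\overline{\eps_{\bar\mu}(y)}$, Lemma \ref{l:step} gives
\begin{align*}
\eps_\mu(y_j)&=(\delta_{\mu,[j+2,j-1]}-\delta_{\mu,[j,j]})+(\delta_{\mu,[j+1,j+1]}-\delta_{\mu,[j+2,j-1]})\\
&=\delta_{\mu,[j+1,j+1]}-\delta_{\mu,[j,j]},
\end{align*}
and $\sum_j\|y_j\|<\infty$. Let $y_0$ be a diagonal coefficient of the representation $[1,1]$, and put $x=\sum_{j\geq0}y_j$. The partial sum $x_N=\sum_{j<N}y_j$ satisfies $\eps_\mu(x_N)=\delta_{\mu,[N,N]}$, and hence $\eps(x_N)=1$. Letting $N\to\infty$ gives $\eps_\mu(x)=0$ and $\eps(x)=1$.

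For $n>3$, take $s$ from Lemma \ref{l:lift} with $m=3$. We show that $s(x)$ has the required properties. First, $\eps(s(x))=\eps(rs(x))=1$. Fix $\mu\in\Irr(\K_n)$ and put $\omega=\eps_\mu\circ s$. For an irreducible representation $v$ of $\K_3$, apply $\id\ten\eps_\mu\ten\eps$ and $\eps\ten\eps_\mu\ten\id$ to the identity $\beta(s(v))=v\dm s(v)\dm v$. This gives
\[
v\,\omega(v)=rP_\mu s(v)=\omega(v)\,v.
\]
So the matrix $\omega(v)$ is scalar, and it vanishes unless $v$ occurs in the restriction of $\mu$. Thus $\omega$ is a finite linear combination of the functionals $\eps_\nu$ with $\nu\in\Irr(\K_3)$, and $\omega(x)=0$.

The norm inequality follows from $\|\eps\|=1$. The dual of $\K_n$ has the AP because $\K_n$ is co-amenable. For $x$ as in the statement, Lemma \ref{l:Q} with $A=\CC$ shows that $\omega_{x,\eps}\in Q$. This functional vanishes on the finitely supported central multipliers and takes the value $1$ at $1$. So the central AP fails.
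\end{proof}

Together with \cite{DFY}, this shows that for $0<q<1$ the dual of $SU_q(n)$ has the central AP exactly when $n=2$.

\subsection{A quantum group of Kac type}
By Tannaka--Krein duality, a unitary fiber functor $F$ on $\Rep(\K_m)$ determines a compact quantum group with the same representation category, whose representations act on the spaces $F(v)$ \cite[\S2.3]{NT}. We construct such a functor for $\K_3$ from a cyclically invariant $3$-tensor. Cyclic tensors coming from triangle presentations were used in a related way in \cite{VaVa,Jo}.

Our tensor comes from a real fiducial vector for $49$ equiangular lines in $\CC^7$. Such vectors, and the description of fiducial vectors by the equations \eqref{e:sic}, are found in Khatirinejad's paper \cite{Kh}, which builds on \cite{Ap}. We include the verification.

Let $b,c$ be the real numbers with $bc=1$ and $b+c=-1-\sqrt2$. Define $f:\mathbb F_7\to\mathbb R$ by
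\[
(f(0),\dots,f(6))=(1,b,b,c,b,c,c).
\]
Note that $f(2t)=f(t)$.

\begin{lem}\label{l:sic}
Let $\nu=\sum_tf(t)^2$. For all $j,l\in\mathbb F_7$,
\begin{equation}\label{e:sic}
G(j,l):=\sum_tf(t)f(t+j)f(t+l)f(t+j+l)=\frac{\nu^2}{8}(\delta_{j,0}+\delta_{l,0}).
\end{equation}
\end{lem}

\begin{proof}
The function $G$ is symmetric, even in each variable, and invariant under $(j,l)\mapsto(2j,2l)$. So it suffices to check $(0,0)$, $(0,1)$, $(1,1)$ and $(1,2)$. Put $p=b+c$. Then $p^2+2p-1=0$, $b^2+c^2=1+2\sqrt2$ and $b^4+c^4=7+4\sqrt2$. Hence $\nu=4+6\sqrt2$ and $\nu^2/8=11+6\sqrt2$. Using $bc=1$, we find
\begin{align*}
G(0,0)&=1+3(b^4+c^4)=22+12\sqrt2,\\
G(0,1)&=(b^4+c^4)+(b^2+c^2)+3=11+6\sqrt2,\\
G(1,1)&=(b^3+c^3)+(b^2+c^2)+3=(p-1)(p^2+2p-1)=0,\\
G(1,2)&=(b^2+c^2)+2p+1=p^2+2p-1=0.\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{p:fiber}
For $q=\sqrt2-1$ there is a unitary fiber functor $F$ on $\Rep(SU_q(3))$ with $\dim F(u)=7$. The associated compact quantum group $\HH$ is of Kac type, and $C(\HH)$ does not have the OAP.
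\end{prop}

\begin{proof}
Here $[2]=q+q^{-1}=\sqrt8$ and $[3]=q^2+1+q^{-2}=7$. We use Kuperberg's presentation \cite{Ku} of the full subcategory of $\Rep(\K_3)$ on the tensor products of $u$ and $\bar u$; see also \cite{El} for specialized values of $q$. Its morphisms are linear combinations of oriented planar trivalent graphs, called webs, in which each vertex is a source or a sink. They are taken modulo isotopy and three relations:
\begin{itemize}
\item a circle equals $[3]$;
\item a bigon equals $[2]$ times a strand;
\item a square equals the sum of the two planar pairings of its four external edges.
\end{itemize}
We have changed the sign of the sink, which turns Kuperberg's $-[2]$ into $[2]$.

The presentation can be normalized so that the adjoint is given by reflecting webs and reversing their orientation. Indeed, cups, caps and vertices lie in one-dimensional morphism spaces. As the circle equals the quantum dimension of $u$, we can take the cups to be a standard solution of the conjugate equations and the caps to be their adjoints. The sink is then a multiple of the adjoint of the source. The multiple is positive, since their composition is $[2][3]$, so rescaling the two vertices by reciprocal factors makes it $1$.

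Let $\kappa>0$ satisfy $\kappa^2\nu=\sqrt8$. For $x,y,z\in\mathbb F_7$, put
\[
C_{xyz}=\begin{cases}\kappa f(t)&\text{if }(y,z)=(x+t,x+3t)\text{ for some }t\in\mathbb F_7,\\0&\text{otherwise.}\end{cases}
\]
If $(y,z)=(x+t,x+3t)$, then $(z,x)=(y+2t,y+3\cdot2t)$. Since $f(2t)=f(t)$, it follows that $C_{yzx}=C_{xyz}$.

Send $u$ and $\bar u$ to $\ell^2(\mathbb F_7)$, the cups to $\sum_x\delta_x\ten\delta_x$, the source to $\sum C_{xyz}\,\delta_x\ten\delta_y\ten\delta_z$, and the caps and the sink to their adjoints. This respects isotopy because $C$ is cyclically invariant. The circle has value $7$. Let $M_x$ be the real matrix $(C_{xyz})_{y,z}$. Sources and sinks read their edges in opposite cyclic orders, so the bigon and square relations become
\begin{gather*}
\Tr(M_{x_1}M_{x_2}^*)=\sqrt8\,\delta_{x_1,x_2},\\
\Tr(M_{x_1}M_{x_2}^*M_{x_3}M_{x_4}^*)=\delta_{x_1,x_2}\delta_{x_3,x_4}+\delta_{x_2,x_3}\delta_{x_4,x_1}.
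\end{gather*}
The first holds because the matrices $M_x$ have disjoint supports and $\kappa^2\nu=\sqrt8$. The second trace is the sum of $\kappa^4f(t_1)f(t_2)f(t_3)f(t_4)$ over the solutions of
\[
x_1+3t_1=x_2+3t_2,\quad x_2+t_2=x_3+t_3,\quad x_3+3t_3=x_4+3t_4,\quad x_4+t_4=x_1+t_1.
\]
If $x_1-x_2+x_3-x_4\neq0$, there are no solutions and both sides of the square relation vanish. Otherwise put $j=(x_1-x_2)/3$ and $l=x_2-x_3$. The solutions are $(t,t+j,t+j+l,t+l)$ with $t\in\mathbb F_7$. By Lemma \ref{l:sic}, the trace is $\kappa^4G(j,l)=\delta_{j,0}+\delta_{l,0}$, as required.

We obtain a $*$-preserving tensor functor, which extends to direct sums and subobjects and so gives $F$. The generating representation of $\HH$ has dimension $7$, equal to its quantum dimension, so $\HH$ is of Kac type. By Theorems \ref{t:scalar} and \ref{t:known}(1), $\wh\HH$ fails the central AP. By Theorem \ref{t:known}(2), $C(\HH)$ fails the OAP.
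\end{proof}

\subsection{Injectivity without the approximation property}\label{s:inj}
Let $0<q<1$ and $m\geq2$, and let $F$ be any unitary fiber functor on $\Rep(\K_m)$. For $n\geq m$, let $\HH_n$ be the compact quantum group associated with the fiber functor $w\mapsto F(r(w))$ on $\Rep(\K_n)$. We write $w^F$ for the representation of $\HH_n$ that corresponds to $w$. We will show that $C(\HH_m)$ is always a retract of $C(\HH_n)$, whereas $\Li(\HH_n)$ is injective as soon as $n\geq2m-1$.

We transport maps from $\K_n$ to $\HH_n$ through linking algebras, a method used in \cite{VaVe,DV}. By \cite[\S3]{BDV}, there are unital $*$-algebras $B_0$ and $\widetilde B_0$, spanned by the entries of unitary matrices
\[
X^v\in\B(H_v,F(v))\ten B_0,\qquad Y^v\in\B(F(v),H_v)\ten\widetilde B_0\qquad(v\in\Rep(\K_m)),
\]
with the following properties. Both families are multiplicative with respect to tensor products, and every intertwiner $S:v\to v'$ satisfies
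\begin{equation}\label{e:natural}
X^{v'}S=F(S)X^v,\qquad SY^v=Y^{v'}F(S).
\end{equation}
Each algebra has a faithful KMS state that annihilates the entries of $X^v$, respectively $Y^v$, for every nontrivial irreducible $v$. There are coactions of $\K_m$ given by $\delta(X^v)=X^v\dm v$ and $\widetilde\delta(Y^v)=v\dm Y^v$.

Let $B$ and $\widetilde B$ be the von Neumann algebras generated in the GNS representations. The states extend to faithful normal states. Recall that a unital $*$-homomorphism defined on a weak* dense $*$-subalgebra extends to a normal embedding if it preserves faithful normal states. This applies to $\delta$, $\widetilde\delta$ and $\beta$.

The algebras $B$ and $\widetilde B$ are injective, by a standard argument. Co-amenability of $\K_m$ gives finitely supported normal states $\omega_i$ that converge to $\eps$ on $\Pol(\K_m)$. The maps $(\id\ten\omega_i)\delta$ are normal, unital, completely positive, state preserving and of finite rank. They converge to the identity on $B_0$, and hence point-weak* on $B$. So $B$ is semidiscrete, and the same argument applies to $\widetilde B$.

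For $w\in\Rep(\K_n)$, the matrices $X^{r(w)}\dm w\dm Y^{r(w)}$ are unitary, natural in $w$, and multiplicative with respect to tensor products. Hence
\[
j_n(w^F)=X^{r(w)}\dm w\dm Y^{r(w)}
\]
defines a unital $*$-homomorphism on $\Pol(\HH_n)$. The product state pulls back to the Haar state, since $h(w)=0$ for nontrivial irreducible $w$. So we obtain a normal embedding
\[
j_n:\Li(\HH_n)\to B\oten\Li(\K_n)\oten\widetilde B.
\]

\begin{lem}\label{l:cov}
Let $v,v'\in\Rep(\K_m)$, and let $Z\in\B(H_{v'},H_v)\ten\Li(\K_n)$ satisfy $\beta(Z)=v\dm Z\dm v'$. Then the entries of $X^v\dm Z\dm Y^{v'}$ lie in $j_n(\Li(\HH_n))$. They lie in $j_n(C(\HH_n))$ if $Z$ has entries in $C(\K_n)$.
\end{lem}

\begin{proof}
For a matrix $Z'$ of the same size as $Z$, put $\Av(Z')=(h\ten\id\ten h)(v^*\beta(Z')v'^*)$, with the entries of $v$ in the first leg and those of $v'$ in the third. The map $\Av$ is bounded and normal, and $\Av(Z)=Z$. By density of $\Pol(\K_n)$, it suffices to show that $X^v\dm\Av(Z')\dm Y^{v'}$ has entries in $j_n(\Pol(\HH_n))$ whenever $Z'$ has entries in $\Pol(\K_n)$.

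By linearity, we may assume that $Z'=S_0wS_0'$, with $w\in\Rep(\K_n)$ and scalar matrices $S_0,S_0'$. Then $\Av(Z')=SwS'$, where $S=h(v^*S_0\,r(w))$ and $S'=h(r(w)S_0'v'^*)$. By invariance of $h$, these are intertwiners $r(w)\to v$ and $v'\to r(w)$. Now \eqref{e:natural} gives
\[
X^v\dm SwS'\dm Y^{v'}=F(S)\,j_n(w^F)\,F(S').\qedhere
\]
\end{proof}

\begin{prop}\label{p:retract}
There is a $*$-homomorphism $C(\HH_n)\to C(\HH_m)$ with a completely bounded right inverse.
\end{prop}

\begin{proof}
We have $j_n(C(\HH_n))\subseteq B\mten C(\K_n)\mten\widetilde B$, and likewise for $m$. The map $\id\ten r\ten\id$ sends $j_n(w^F)$ to $j_m(r(w)^F)$, so it maps $j_n(C(\HH_n))$ into $j_m(C(\HH_m))$. Let $s$ be as in Lemma \ref{l:lift}. Then $\id\ten s\ten\id$ sends $j_m(v^F)$ to $X^v\dm s(v)\dm Y^v$, and $\beta(s(v))=v\dm s(v)\dm v$. By Lemma \ref{l:cov}, it maps $j_m(C(\HH_m))$ into $j_n(C(\HH_n))$. Since $rs=\id$, it is the required right inverse.
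\end{proof}

For $n\geq2m-1$, the two-sided action of $SU(m)\times SU(m)$ on $SU(n)$ is essentially free. The next lemma is a quantum substitute for this fact.

\begin{lem}\label{l:free}
Let $n\geq2m-1$. There are a type I von Neumann algebra $\n$ and a unital $*$-homomorphism $\rho:C(\K_n)\to\n$ with the following properties, where $\mathsf M=\Li(\K_m)\oten\n\oten\Li(\K_m)$.
\begin{enumerate}
\item The map $\Xi=(r\ten\rho\ten r)\Gamma^{(2)}$ extends to a normal embedding $\Li(\K_n)\to\mathsf M$.
\item There is a normal unital completely positive map $\Pi:\mathsf M\to\Li(\K_n)$ such that $\Pi\,\Xi=\id$ and $\beta\,\Pi=(\id\ten\Pi\ten\id)(\Gamma\ten\id_\n\ten\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathsf w_m\in S_m\subseteq S_n$ and $\mathsf w_n\in S_n$ be the longest elements. The element $\mathsf w_m$ involves only the simple reflections with indices $1,\dots,m-1$. Its conjugate $\mathsf w_n\mathsf w_m\mathsf w_n$ involves only those with indices $n-m+1,\dots,n-1$. These sets are disjoint because $n\geq2m-1$, so $\mathsf w_m\mathsf w_n\mathsf w_m\mathsf w_n$ has length $2\ell(\mathsf w_m)$. Hence $\mathsf w'=\mathsf w_m\mathsf w_n\mathsf w_m$ has length $\ell(\mathsf w_n)-2\ell(\mathsf w_m)$. Choose reduced words $\mathbf i$ for $\mathsf w_m$ and $\mathbf j$ for $\mathsf w'$. Then $\mathbf{iji}$ is a reduced word for $\mathsf w_n$.

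Put $\n=\Li(T_n;\B(H_{\mathbf j}))$ and $\rho(x)(t)=(\pi_{\mathbf j}*\chi_t)(x)$. By Theorem \ref{t:soib} and \eqref{e:twist}, the formula
\[
\widetilde x(t)=(\pi_{\mathbf i}*\pi_{\mathbf j}*\chi_t*\pi_{\mathbf i})(x)
\]
defines an isomorphism $x\mapsto\widetilde x$ of $\Li(\K_n)$ onto $\Li(T_n;\B(H_{\mathbf{iji}}))$. In the same way, identify the two copies of $\Li(\K_m)$ in $\mathsf M$ with $\Li(T_m;\B(H_{\mathbf i}))$, the first through $\pi_{\mathbf i}*\chi_a$ and the second through $\chi_{a'}*\pi_{\mathbf i}$. Then
\[
\mathsf M=\Li(T_m\times T_n\times T_m;\B(H_{\mathbf{iji}})).
\]
Write $z(a)=1\ten z_{\mathbf j}(a)\ten1$ and $\varsigma=\varsigma_{\mathbf j}$. By \eqref{e:twist},
\begin{equation}\label{e:Xi}
\Xi(x)(a,t,a')=\Ad z(a)\bigl(\widetilde x(\varsigma(a)ta')\bigr).
\end{equation}
The homomorphism $(a,t,a')\mapsto\varsigma(a)ta'$ maps onto $T_n$, so it preserves Haar measure. Thus \eqref{e:Xi} proves (1).

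Define an action $\gamma$ of $T_m\times T_m$ on $\mathsf M$ by
\[
(\gamma_{c,c'}g)(a,t,a')=\Ad z(c)^*\bigl(g(ac,\ \varsigma(c)^{-1}tc'^{-1},\ c'a')\bigr).
\]
An element $g$ is fixed exactly when $(a,t,a')\mapsto\Ad z(a)^*(g(a,t,a'))$ is invariant under translation by the kernel of the above homomorphism. Since $x\mapsto\widetilde x$ is onto, \eqref{e:Xi} shows that the fixed point algebra is precisely $\Xi(\Li(\K_n))$. We can therefore define
\[
\Pi=\Xi^{-1}\circ\int_{T_m\times T_m}\gamma_{c,c'}\,dc\,dc'.
\]

The automorphism $\gamma_{c,c'}$ is the tensor product of the right translation $(\id\ten\chi_c)\Gamma$, an automorphism of $\n$, and the left translation $(\chi_{c'}\ten\id)\Gamma$. Put $\beta'=\Gamma\ten\id_\n\ten\Gamma$. Co-associativity gives
\[
\beta'\gamma_{c,c'}=(\id\ten\gamma_{c,c'}\ten\id)\beta',\qquad\beta'\,\Xi=(\id\ten\Xi\ten\id)\beta.
\]
Together these prove (2).
\end{proof}

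\begin{thm}\label{t:inj}
For every unitary fiber functor $F$ on $\Rep(SU_q(m))$ and every $n\geq2m-1$, the von Neumann algebra $\Li(\HH_n)$ is injective.
\end{thm}

\begin{proof}
We use the notation of Lemma \ref{l:free}. The algebra $\mathsf R=B\oten\n\oten\widetilde B$ is injective, and $\Delta=\delta\ten\id_\n\ten\widetilde\delta$ is a normal embedding of $\mathsf R$ in $B\oten\mathsf M\oten\widetilde B$. For $w\in\Rep(\K_n)$,
\begin{align*}
(\id\ten\Xi\ten\id)j_n(w^F)&=X^{r(w)}\dm r(w)\dm\rho(w)\dm r(w)\dm Y^{r(w)}\\
&=\Delta\bigl(X^{r(w)}\dm\rho(w)\dm Y^{r(w)}\bigr).
\end{align*}
So we have normal unital completely positive maps
\begin{align*}
\Phi&=\Delta^{-1}(\id\ten\Xi\ten\id)j_n:\Li(\HH_n)\to\mathsf R,\\
\Psi&=(\id\ten\Pi\ten\id)\Delta:\mathsf R\to B\oten\Li(\K_n)\oten\widetilde B,
\end{align*}
and $\Psi\Phi=j_n$.

We claim that $\Psi$ takes values in $j_n(\Li(\HH_n))$. Let $v,v'\in\Rep(\K_m)$ and $A\in\B(H_{v'},H_v)\ten\n$. Then
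\[
\Psi(X^v\dm A\dm Y^{v'})=X^v\dm Z\dm Y^{v'},\qquad\text{where }Z=\Pi(v\dm A\dm v').
\]
Lemma \ref{l:free}(2) gives $\beta(Z)=v\dm Z\dm v'$. By Lemma \ref{l:cov}, the entries of $X^v\dm Z\dm Y^{v'}$ lie in $j_n(\Li(\HH_n))$. The entries of the matrices $X^v\dm A\dm Y^{v'}$ span a weak* dense subspace of $\mathsf R$, so the claim follows by normality.

Thus the identity map of $\Li(\HH_n)$ factors through the injective algebra $\mathsf R$ by the unital completely positive maps $\Phi$ and $j_n^{-1}\Psi$. Hence $\Li(\HH_n)$ is injective.
\end{proof}

\begin{thm}\label{t:counter}
There is a discrete quantum group $\G$ such that $\Li(\Gh)$ is injective and $\G$ does not have the AP. In particular, $\G$ is neither amenable nor weakly amenable. One can take $\Gh$ to be a compact matrix quantum group with a $9$-dimensional fundamental representation, monoidally equivalent to $SU_q(5)$ for $q=\sqrt2-1$.
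\end{thm}

\begin{proof}
Take $m=3$ and the functor $F$ of Proposition \ref{p:fiber}, and let $\Gh=\HH_5$. Its fundamental representation has dimension $7+2$. By Theorem \ref{t:inj}, $\Li(\HH_5)$ is injective. If $\G$ had the AP, then $C(\HH_5)$ would have the OAP by Remark \ref{r:discrete}. By Proposition \ref{p:retract}, so would $C(\HH_3)$, contrary to Proposition \ref{p:fiber}. Finally, for discrete quantum groups both amenability and weak amenability imply the AP \cite{DKV}.
\end{proof}

\begin{cor}
For this $\G$, no net of Fej\'er pairs satisfies \eqref{e:fejer} for the trivial action on $\B(\ell^2)$. Nevertheless, there is a net of finite families $(a_{\iota,k},a'_{\iota,k})_k$ in $\Pol(\Gh)$ such that
\[
T=w^*\text{-}\lim_\iota\sum_kE(Ta_{\iota,k})\,a'_{\iota,k}
\]
for every trivial action on a von Neumann algebra and every $T$ in its crossed product.
\end{cor}

\begin{proof}
The first assertion follows from the proof of Theorem \ref{t:fejer}, since such a net would give the AP. For a trivial action, $E(Ta)a'=(\Phi_{a,a'}\ten\id)(T)$, where $\Phi_{a,a'}(y)=\wh\varphi(ya)a'$. Let $a,a'$ range over $\Pol(\Gh)$. The functionals $\wh\varphi(\,\cdot\,a)$ are norm dense in $L^1(\Gh)$, and $\Pol(\Gh)$ is weak* dense in $\Li(\Gh)$. So the stable point-weak* closure of the span of the $\Phi_{a,a'}$ contains all normal finite rank maps. As $\Li(\Gh)$ is injective, hence semidiscrete, this closure contains the identity. By \cite[Proposition 1.7]{HK}, the convergence persists after tensoring with any von Neumann algebra.
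\end{proof}

\begin{remark}
If one only wants a non-amenable example, Theorem \ref{t:inj} gives a smaller one. Take $m=2$ and $q+q^{-1}=4$, and choose $F$ so that $\HH_2$ is the free orthogonal quantum group of the standard symplectic $4\times4$ matrix \cite{BDV}. It is of Kac type and not co-amenable \cite[\S2.7]{NT}, so $C(\HH_2)$ is not nuclear \cite{Ru}. By Proposition \ref{p:retract}, $C(\HH_3)$ is not nuclear either. Thus $\wh\HH_3$ is not amenable, while $\Li(\HH_3)$ is injective.
\end{remark}

\begin{remark}
In both examples the obstruction is visible in the reduced $C^*$-algebra. They do not decide whether nuclearity of $C(\Gh)$ implies amenability of a discrete quantum group $\G$, or whether the OAP of $C(\Gh)$ implies the AP.
\end{remark}

\end{document}
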